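# Dense polynomial ideals on the polydisc: the Douglas–Paulsen conjecture and cyclic polynomials in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which polynomial ideals are dense in a weighted Hardy space of the polydisc $\mathbb D^n$, for every $n$ and every doubling weight. As consequences, we prove the Douglas–Paulsen conjecture for $H^2(\mathbb D^n)$ and characterize the cyclic polynomials in all anisotropic Dirichlet spaces of $\mathbb D^n$.

## 1. Introduction

Let $\mathcal P=\mathbb C[z_1,\dots,z_n]$, $[n]=\{1,\dots,n\}$ and $\mathbb N=\{0,1,\dots\}$. A weight $w:\mathbb N^n\to(0,\infty)$ is *doubling* if $w(k)/w(l)$ is bounded over all pairs with $\frac12\le\frac{1+k_i}{1+l_i}\le2$ for every $i$. Let $H_w$ be the space of holomorphic functions on $\mathbb D^n$ with
$$\|h\|_w^2=\sum_k w(k)|\hat h(k)|^2<\infty .$$
The weight $1$ gives the Hardy space. The weight $\prod_i(1+k_i)^{\alpha_i}$, $\alpha\in\mathbb R^n$, gives the Dirichlet-type space $\mathfrak D_\alpha$. For an ideal $I\subset\mathcal P$, write $[I]$ for its closure in $H_w$ and $V(I)$ for its zero set in $\mathbb C^n$. A polynomial is *cyclic* if it generates a dense ideal.

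### Previous results

**Closed ideals.** Douglas and Paulsen [DP] conjectured that an ideal is closed in $\mathcal P$ for the $H^2(\mathbb D^n)$ topology exactly when every component of its variety meets $\mathbb D^n$. Here embedded components count. Sufficiency is known [DPSY]. Necessity amounts to showing that an ideal with no zeros in $\mathbb D^n$ is dense.

Neuwirth, Ginsberg and Newman [NGN] proved this for principal ideals. Gelca proved the conjecture for $n=2$ [G1] and obtained Bergman space analogues [G2]. Mironov and Sampat [MS] treat products of a principal ideal and an ideal of finite codimension. To my knowledge the conjecture has remained open for every $n\ge3$.

**Cyclic polynomials.** The cyclic polynomials of $\mathfrak D_\alpha$ are known for $n=1$ [BS] and $n=2$ [BKKLSS, KKRS]. Nailwal and Zalar [NZ] extended the bidisc result to mixed weights. For $n\ge3$ there are partial results [B], and the problem is recorded as open in [MS].

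Sampat [Sa] recently settled the total-degree weights $(1+k_1+\dots+k_n)^s$ in every dimension, together with their analogues on products of balls. For those weights on the polydisc, only the dimension of $V(p)\cap\mathbb T^n$ matters. For $\mathfrak D_\alpha$ this is already false when $n=2$.

### New results

**Theorem A.** *Let $w$ be doubling with $w(k)=O(1+|k|)$, as for the Hardy and Bergman spaces. An ideal $I\subset\mathcal P$ is dense in $H_w$ if and only if $V(I)\cap\mathbb D^n=\emptyset$. More generally, if $I=\bigcap Q_j$ is an irredundant primary decomposition, then*
$$[I]\cap\mathcal P=\bigcap\{Q_j: V(Q_j)\cap\mathbb D^n\ne\emptyset\}.$$
*In particular, the Douglas–Paulsen conjecture holds for all $n$.*

For $F\subset[n]$, let $\pi_Fz=z_F$ be the coordinate projection, and regard $\mathbb R^F$ as a subspace of $\mathbb R^n$. On $\mathbb T^F$ use angle coordinates $z_j=e^{ix_j}$.

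A *patch* is a nonempty connected embedded real-analytic submanifold $M\subset\mathbb T^F$ on which every $\pi_G$, $G\subset F$, has constant rank. Let $\mathcal N_x\subset\mathbb R^F$ be its normal space at $x$, and put
$$\Gamma_x=\mathcal N_x\cap[0,\infty)^n,\qquad \delta_M(G)=|G|-\operatorname{rank}(\pi_G|_M).$$
A *positive set* of $M$ is the support of a nonzero vector of $\Gamma_x$. We will see that the positive sets do not depend on $x$, and that every semialgebraic subset of $\mathbb T^F$ is a finite union of patches.

**Theorem B.** *Let $\alpha\in\mathbb R^n$, and let $p\in\mathcal P$ have no zeros in $\mathbb D^n$. Write $V(p)\cap\mathbb T^n$ in any way as a finite union of patches. Then $p$ is cyclic in $\mathfrak D_\alpha$ if and only if each of these patches $M$ has a positive set $G$ with*
$$\alpha(G):=\sum_{i\in G}\alpha_i\le\delta_M(G).$$
*The same holds for the mixed weights $\prod_{\emptyset\neq A\subset[n]}(1+\sum_{i\in A}k_i)^{\alpha_A}$, $\alpha_A\in\mathbb R$, with $\alpha(G)=\sum_{A\cap G\ne\emptyset}\alpha_A$.*

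Both theorems follow from one criterion. For a cone $\Gamma\subset[0,\infty)^n$ put
$$\Sigma_w(\Gamma)=\sum_{k\in\mathbb N^n,\ \operatorname{dist}(k,\Gamma)\le1}\frac1{w(k)},$$
using the sup norm on $\mathbb R^n$. Call a patch *thin* if $\Sigma_w(\Gamma_x)=\infty$. This too turns out not to depend on $x$. Define the semialgebraic sets
$$E_F(I)=\pi_F\big(V(I)\cap(\mathbb T^F\times\mathbb D^{[n]\setminus F})\big).$$

**Theorem C.** *Let $w$ be any doubling weight. An ideal $I$ is dense in $H_w$ if and only if $V(I)\cap\mathbb D^n=\emptyset$ and, for every nonempty $F$, every patch contained in $E_F(I)$ is thin. It suffices to test any finite family of patches whose union is $E_F(I)$.*

### Method

The starting point is the corona argument of Torkinejad Ziarati [T], which follows a one-variable argument in [EKZ]; see also [APRSS]. He solves corona problems for the family of pairs $(1-\lambda g,f)$, with bounds polynomial in $\lambda$, and passes to the quotient by $f$. Together with Łojasiewicz's inequality, this puts a power of $g$ in $[f]$.

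We apply this idea to the family $(\zeta^l,p_1,\dots,p_r)$, $l\in\mathbb N$, where $\zeta$ is a monomial and the $p_j$ generate a prime ideal. The polynomial bounds now give a local smooth functional calculus in the quotient. It turns a functional annihilating the ideal into a distribution on a torus, which we study by Fourier analysis. Reduction to prime ideals already appears in [G1].

## 2. Preliminaries

We use the sup norm for real vectors and the Euclidean norm for tuples of complex functions. The following facts are standard.

**(S1)** [BCR] Projections and closures of semialgebraic sets are semialgebraic. Such a set has finitely many connected components, all semialgebraic. It is a finite union of connected semialgebraic analytic submanifolds, which can be chosen so that a given semialgebraic map is analytic on each. Semialgebraic surjections have semialgebraic sections.

**(S2)** (Łojasiewicz; [BCR, 2.6.7]) If $f,g$ are continuous semialgebraic functions on a compact semialgebraic set and $f^{-1}(0)\subset g^{-1}(0)$, then $|g|^a\lesssim|f|$ for some integer $a\geq 1$.

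**(S3)** [St, VI.2] A nonempty closed set $Y$ in Euclidean space has a regularized distance $\Delta\asymp\operatorname{dist}(\cdot,Y)$. It is smooth off $Y$, with $|D^\beta\Delta|\lesssim\Delta^{1-|\beta|}$ for derivatives of order $|\beta|$.

**(S4)** [H2, 2.3.3] A compactly supported distribution of order at most $s$ annihilates every $C^s$ function whose derivatives of order at most $s$ vanish on its support.

**(S5)** Let $\mathcal N\subset\mathbb R^n$ be a subspace and $\Gamma=\mathcal N\cap[0,\infty)^n$. Write $\xi^\pm$ for coordinatewise positive and negative parts.

- (a) For $\xi\in\mathcal N$, $\operatorname{dist}(\xi,\Gamma)\lesssim|\xi^-|$ (Hoffman [Ho]).
- (b) There are nonnegative vectors $\xi\in\mathcal N$ and $t\in\mathcal N^\perp$ with complementary supports (Tucker; [R, 22.7]).
- (c) If a product of intervals misses $\mathcal N$, then $t\cdot\xi>0$ on that product for some $t$ of minimal support in $\mathcal N^\perp\setminus\{0\}$ [R, 22.6]. There are finitely many such $t$ up to scaling.

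### Weights

Extend $w$ to $[0,\infty)^n$ by $w(\xi)=w(\lfloor\xi\rfloor)$. Iterating the doubling condition gives $\kappa\geq0$ with
$$\frac{w(\xi)}{w(\eta)}\lesssim\max_i\Big\{\frac{1+\xi_i}{1+\eta_i},\frac{1+\eta_i}{1+\xi_i}\Big\}^\kappa\le(1+|\xi-\eta|)^\kappa. \tag{1}$$
So $z^l$ has multiplier norm $O((1+|l|)^{\kappa/2})$.

Let $A^m$ be the algebra of holomorphic functions in $C^m(\overline{\mathbb D}^n)$, and fix an integer $m_0>n+\kappa/2$. The Taylor series of $g\in A^{m_0}$ converges in multiplier norm. Hence
$$\|gh\|_w\lesssim\|g\|_{C^{m_0}}\|h\|_w,\qquad A^{m_0}[I]\subset[I]. \tag{2}$$

Suppose $\Gamma$ is generated by linearly independent nonnegative vectors $v_1,\dots,v_r$, and put $v(\eta)=\sum\eta_jv_j$. Then
$$\Sigma_w(\Gamma)<\infty\iff\sum_{\eta\in\mathbb N^r}\frac1{w(v(\eta))}<\infty. \tag{3}$$
Indeed, each point occurring in either sum lies within a fixed distance of at least one, and of boundedly many, points of the other, so (1) applies. Likewise, if $\Gamma\subset\mathbb R^F$, restricting $\Sigma_w(\Gamma)$ to $k\in\mathbb N^F$ does not affect convergence.

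### Patches

On a patch, $\dim(\mathcal N_x\cap\mathbb R^G)=\delta_M(G)$ is constant. A *circuit* is a minimal set $C$ with $\delta_M(C)>0$. For a circuit, $\mathcal N_x\cap\mathbb R^C$ is a line spanned by a vector with support exactly $C$. This line varies continuously, so its sign pattern is independent of $x$. The circuit is *positive* if the spanning vector can be taken nonnegative.

If $\xi$ spans an extreme ray of $\Gamma_x$ and has support $G$, then $\delta_M(G)=1$, since otherwise $\xi$ could be perturbed both ways within $\Gamma_x$. Thus $G$ is a positive circuit. By Carathéodory's theorem, $\Gamma_x$ is a finite union of cones generated by linearly independent positive circuit vectors. The positive sets are therefore the nonempty unions of positive circuits.

Every semialgebraic $E\subset\mathbb T^F$ is a finite union of patches. To see this, decompose $E$ by (S1), remove from each piece the lower-dimensional set where some projection has nonmaximal rank, and induct on dimension.

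## 3. Distributions on a patch

Put $W_B(\xi)=w(\xi^+)(1+|\xi^-|)^B$. A distribution $T$ on $\mathbb T^F$ has *finite energy* if
$$\sum_{k\in\mathbb Z^F}\frac{|T(z^k)|^2}{W_B(k)}<\infty\quad\text{for some }B\ge0.$$
Write $W=W_B$ and $\|f\|_W^2=\sum W(k)|\hat f(k)|^2$. Since $W(k+l)\lesssim(1+|l|)^{\kappa+B}W(k)$, such a $T$ satisfies, for some $s$,
$$|T(\phi f)|\lesssim\|\phi\|_{C^s}\|f\|_W\qquad(\phi,f\in C^\infty(\mathbb T^F)). \tag{4}$$
In particular $\phi T$ has finite energy.

In the rest of this section we restrict $w$ to $\mathbb N^F$ and relabel so that $F=[n]$. For $\nu\in\mathbb Z^n$ put
$$Q_\nu=\{\xi:\nu_i\le\operatorname{arsinh}\xi_i<\nu_i+1\text{ for all }i\},\qquad R_i=e^{|\nu_i|}.$$
The $i$th side of $Q_\nu$ has length $\asymp R_i$, and $1+|\xi_i|\asymp R_i$ on $Q_\nu$. By (1), $W$ is comparable on $Q_\nu$ to a number $W_\nu$, and for some $A$,
$$W_\nu\lesssim e^{A|\nu-\nu'|}W_{\nu'}. \tag{5}$$
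We also use
$$|\sinh s-\sinh t|\gtrsim e^{\max(|s|,|t|)}\ge e^{|s-t|/2}\qquad(|s-t|\ge1). \tag{6}$$
Fix a patch $M$ and a point $x_0\in M$. Write $\mathcal N=\mathcal N_{x_0}$ and $\Gamma=\Gamma_{x_0}$.

**Proposition 1.** *If $\Sigma_w(\Gamma)=\infty$, then $x_0$ has a neighbourhood $U$ such that no nonzero distribution of finite energy is supported in $M\cap U$.*

*Proof.* By (3), there are independent vectors $v_1,\dots,v_r\in\Gamma$, whose supports $C_j$ are positive circuits, with $\sum_\eta1/w(v(\eta))=\infty$.

By the constant rank theorem, $\pi_{C_j}$ maps a neighbourhood of $x_0$ in $M$ onto a hypersurface with normal $v_j$. So there is a smooth real function $\rho_j$, depending only on $x_{C_j}$, that vanishes on $M$ near $x_0$ and has $\nabla\rho_j(x_0)=v_j$. Choose a small cube $U$ about $x_0$ such that $\rho=(\rho_1,\dots,\rho_r)$ vanishes on $M\cap U$, is a submersion near $\overline U$, and satisfies
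$$\tfrac12v(\eta)_i\le\partial_i(\eta\cdot\rho)\le2v(\eta)_i\quad\text{on }U,\qquad\eta\in\mathbb N^r. \tag{7}$$

Fix $\phi\in C_c^\infty(U)$. For finitely supported $c=(c_\eta)_{\eta\in\mathbb N^r}$, put $\Theta c=\phi\sum c_\eta e^{i\eta\cdot\rho}$. We claim that, for every $B$,
$$\|\Theta c\|_W^2\lesssim\sum_\eta w(v(\eta))|c_\eta|^2. \tag{8}$$

The image of Lebesgue measure on $U$ under $\rho$ has bounded density and bounded support. Hence Parseval's identity gives
$$\Big\|\sum c_\eta e^{i\eta\cdot\rho}\Big\|_{L^2(U)}\lesssim\|c\|_2. \tag{9}$$
The same holds for any subfamily of the $\rho_j$.

Let $\Pi_{\nu'}$ be the Fourier projection onto $Q_{\nu'}$. By (5) and Young's convolution inequality on $\mathbb Z^n$, (8) follows once we show that, for every $L$,
$$\|\Pi_{\nu'}\Theta c\|_2\lesssim_L e^{-L|\nu-\nu'|}\|c\|_2\quad\text{whenever }v(\operatorname{supp}c)\subset Q_\nu. \tag{10}$$

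For bounded $|\nu-\nu'|$ this follows from (9). Otherwise choose $j_0$ with $|\nu_{j_0}-\nu'_{j_0}|=|\nu-\nu'|$; relabelling, say $j_0=1$. Put $R=e^{\max(|\nu_1|,|\nu_1'|)}\ge e^{|\nu-\nu'|/2}$. Split $\eta=(\eta',\eta'')$ and $\rho=(\rho',\rho'')$, where a single prime collects the indices $j$ with $1\in C_j$. Then $|\eta'|\lesssim R$ on the support of $c$, and $\rho''$ depends only on $y=(x_2,\dots,x_n)$.

For $k\in Q_{\nu'}$, (6) and (7) give $|\partial_1(\eta'\cdot\rho')-k_1|\gtrsim R$. The higher derivatives of $\eta'\cdot\rho'$ are $O(R)$. Integration by parts therefore gives
$$b_{\eta',k_1}(y):=\frac1{2\pi}\int\phi\, e^{i(\eta'\cdot\rho'-k_1x_1)}dx_1=O_L(R^{-L}).$$
The $k_1$th Fourier coefficient of $\Theta c$ in $x_1$ is
$$\sum_{\eta'}b_{\eta',k_1}(y)\sum_{\eta''}c_{\eta',\eta''}e^{i\eta''\cdot\rho''(y)}.$$
By (9) for $\rho''$, each inner sum has $L^2$ norm $O(\|c\|_2)$ on the relevant cube. There are $O(R^r)$ values of $\eta'$ and $O(R)$ values of $k_1$. Since $L$ is arbitrary, (10) follows, and with it (8).

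Now suppose $T\ne0$ has finite energy and is supported in $M\cap U$. By (S4), $\rho^\beta T=0$ for all monomials $\rho^\beta$ of large degree. Replace $T$ by a nonzero $\rho^\beta T$ of maximal degree. It still has finite energy, and now $\rho_jT=0$ for all $j$. Thus $e^{i\eta\cdot\rho}T=T$, and (8) gives
$$|T(\phi)|\Big|\sum c_\eta\Big|=|T(\Theta c)|\lesssim\Big(\sum w(v(\eta))|c_\eta|^2\Big)^{1/2}.$$
Take $c_\eta=1/w(v(\eta))$ on finite sets exhausting $\mathbb N^r$. Divergence forces $T(\phi)=0$. As $\phi$ was arbitrary, $T=0$, a contradiction. ∎

**Proposition 2.** *If $\Sigma_w(\Gamma)<\infty$, then $x_0$ has a neighbourhood $U$ such that every measure $\mu$ with a smooth, compactly supported density on $M\cap U$ has finite energy.*

*Proof.* **Step 1: lattice points near $\mathcal N$.** Take $B=\kappa+n+1$ and $\mathcal L=\{k\in\mathbb Z^n:\operatorname{dist}(k,\mathcal N)\le1\}$. By (S5a), each $k\in\mathcal L$ satisfies $|k-k'|\lesssim1+|k^-|$ for some $k'\in\mathbb N^n$ with $\operatorname{dist}(k',\Gamma)\le1$. By (1),
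$$\frac1{W(k)}\lesssim\frac{(1+|k^-|)^{\kappa-B}}{w(k')}\lesssim\frac{(1+|k-k'|)^{-n-1}}{w(k')}.$$
Hence $\sum_{\mathcal L}1/W<\infty$.

**Step 2: counting by boxes.** Call $J\subset[n]$ a *base* if $\pi_J:\mathcal N\to\mathbb R^J$ is bijective. Put $m_\nu=\min_J\prod_{j\in J}R_j$, the minimum being over bases. Then $m_\nu\le e^{n|\nu-\nu'|}m_{\nu'}$.

For each $\nu$ fix a minimizing base $J$. On $\mathcal N$ write $\xi_i=\sum_{j\in J}c_{ij}\xi_j$ for $i\notin J$. If $c_{ij}\ne0$, exchanging $j$ for $i$ gives another base, so $R_j\le R_i$.

Suppose $\xi^0\in Q_\nu\cap\mathcal N$. Consider all $\xi\in\mathcal N$ with $\xi_j\in\mathbb Z$ and $|\xi_j|\le\varepsilon R_j$ for $j\in J$. They satisfy $|\xi_i|\lesssim\varepsilon R_i$ for every $i$. For a small fixed $\varepsilon$, the points $\lfloor\xi^0+\xi\rfloor$ are $\gtrsim m_\nu$ distinct points of $\mathcal L$, lying in boxes $Q_{\nu'}$ with $|\nu-\nu'|\lesssim1$. Step 1 now gives
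$$\sum_{\nu:\,Q_\nu\cap\mathcal N\ne\emptyset}m_\nu/W_\nu<\infty. \tag{11}$$

**Step 3: decay away from $\mathcal N$.** Let $d=d_\nu=\min\{|\nu-\nu'|:Q_{\nu'}\cap\mathcal N\ne\emptyset\}$. By (5), (11) and the growth bound on $m_\nu$, it suffices to prove that, for every $L$,
$$\sum_{k\in Q_\nu}|\mu(z^k)|^2\lesssim_L e^{-Ld}m_\nu. \tag{12}$$

Since $J$ is a base, the $x_i$ with $i\notin J$ are coordinates on $M$ near $x_0$. For fixed $k_J$, Parseval's identity in these coordinates bounds the sum over the other frequencies by a constant. There are $O(m_\nu)$ values of $k_J$. This proves (12) for $d\le2$.

Let $d\ge3$. The box $\{\xi:|\operatorname{arsinh}\xi_i-\nu_i|\le d-1\text{ for all } i\}$ misses $\mathcal N$. By (S5c), $t\cdot\xi>0$ on this box for a unit vector $t\in T_{x_0}M$ of minimal support $D$. Put $R=\max_{i\in D}R_i$.

Given $k\in Q_\nu$, move each $\operatorname{arsinh}k_i$, $i\in D$, by $d-2$ in the direction of $-t_i$. The resulting point $\xi$ is in the box, so (6) gives
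$$t\cdot k>\sum_{i\in D}|t_i||k_i-\xi_i|\gtrsim R+e^{d/2}. \tag{13}$$
Since $t\cdot k\lesssim R$, we also get $R\gtrsim e^{d/2}$.

Let $G=[n]\setminus D$. By minimality of $D$, the kernel of $\pi_G$ on $T_{x_0}M$ is $\mathbb Rt$. Enlarge $G\setminus J$ to a maximal set $H\subset G$ such that the $dx_i$, $i\in H$, are independent on $T_{x_0}M$. Choose coordinates $(y,s)$ on $M$ with $y=x_H$, $s\in\mathbb R$, and $\partial_sx=t$ at $x_0$. As $\pi_G$ has constant rank, $x_G$ depends only on $y$.

By (13), $k_D\cdot\partial_sx_D\gtrsim R$ on $M\cap U$ if $U$ is small. One $U$ serves for all $\nu$, because there are finitely many choices of $J,t,H$. Writing $\phi$ for the density of $\mu$,
$$\mu(z^k)=\int e^{ik_G\cdot x_G(y)}\Big(\int e^{ik_D\cdot x_D(y,s)}\phi(y,s)\,ds\Big)dy .$$
The inner integral is $O_L(R^{-L})$ by integration by parts. Apply Parseval's identity in $k_H$ and count the other frequencies. Since $[n]\setminus H\subset J\cup D$,
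$$\sum_{k\in Q_\nu}|\mu(z^k)|^2\lesssim R^{-2L}\prod_{i\notin H}R_i\le R^{n-2L}m_\nu .$$
This proves (12). ∎

Together, the two propositions show that the subsets of $M$ where $\Sigma_w(\Gamma_x)$ is finite and where it is infinite are both open. So thinness does not depend on $x$.

Suppose a patch $M$ lies in a finite union of thin patches $M_j$. By Baire's theorem, an open piece of $M$ lies in some $M_j$. There the cone of $M$ contains that of $M_j$, so $M$ is thin. This proves the last sentence of Theorem C.

## 4. Corona lemmas with polynomial bounds

In this section $C^m$ means $C^m(\overline{\mathbb D}^n)$, with $m\ge1$.

**Lemma 3.** *A $\bar\partial$-closed $(0,s)$-form $\omega$ of class $C^{m+n}$, $s\ge1$, equals $\bar\partial u$ for some $u$ with $\|u\|_{C^m}\lesssim\|\omega\|_{C^{m+n}}$.*

*Proof.* This is the Dolbeault–Grothendieck argument. Let $\mathcal K_j$ extend a function across $|z_j|=1$ by higher-order reflection, cut it off, and convolve it in $z_j$ with $1/(\pi z_j)$. This operator is bounded on $C^k$ for $k\le m+n$. It is a right inverse of $\partial/\partial\bar z_j$ and preserves holomorphy in the other variables.

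Suppose $\omega$ involves only $d\bar z_1,\dots,d\bar z_j$. Its coefficients are then holomorphic in the later variables. Write $\omega=d\bar z_j\wedge a+b$, with $a,b$ free of $d\bar z_j$. The form $\omega-\bar\partial\mathcal K_ja$ is closed, involves only $d\bar z_1,\dots,d\bar z_{j-1}$, and has lost at most one derivative. After $n$ steps the remainder is zero. ∎

Put $m^*=m+n^2+2n+2$. In the next lemma, the constants and the integer $b$ depend only on $m,n,r,a$.

**Lemma 4.** *Let $g=(g_1,\dots,g_r)\in(A^{m^*})^r$ have no zero in $\mathbb D^n$. Let $\Lambda\ge1$ and $\|g\|_{C^{m^*}}\le\Lambda$.*

*(i) Let $\omega$ be a smooth $\bar\partial$-closed $(0,s)$-form on $\mathbb D^n$, $s\geq0$, with $|D^\beta\omega|\le\Lambda|g|^{m^*}$ for $|\beta|\le m^*$. Then $\omega=\sum g_j\omega_j$, where $\bar\partial\omega_j=0$ and $\|\omega_j\|_{C^m}\lesssim\Lambda^b$.*

*(ii) Let $h\in A^{m^*}$, $\|h\|_{C^{m^*}}\le\Lambda$, and $|h|^a\le\Lambda|g|$ for an integer $a\geq1$. Then $h^{(a+1)m^*}=\sum g_ju_j$, where $u_j\in A^m$ and $\|u_j\|_{C^m}\lesssim\Lambda^b$.*

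*Proof.* We use the Koszul complex as in [H1]. On forms with values in $\bigwedge\mathbb C^r$, let $\iota$ be contraction with $g$ and let $\bar\partial$ act componentwise. These operators commute, and $\iota^2=0$. With $\sigma=\bar g/|g|^2$, we have $\iota(\sigma\wedge\tau)=\tau$ whenever $\iota\tau=0$.

Define $\tau_1=\sigma\wedge\omega$ and $\tau_{j+1}=\sigma\wedge\bar\partial\tau_j$ for $j\le n$. Inductively, $\iota\tau_1=\omega$ and $\iota\tau_{j+1}=\bar\partial\tau_j$. Also $\bar\partial\tau_{n+1}=0$ for reasons of degree.

We have $|D^\beta\sigma|\lesssim\Lambda^{|\beta|}|g|^{-1-|\beta|}$. In a derivative of $\tau_j$ of order at most $m+n^2+1$, the factors coming from $\sigma$ therefore contribute at most $m^*$ negative powers of $|g|$. The hypothesis on $\omega$ cancels them. So $\tau_j$ extends to a $C^{m+n^2}$ form on the closed polydisc, with norm polynomially bounded in $\Lambda$.

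Put $\gamma_{n+1}=\tau_{n+1}$. For $j=n,\dots,1$, solve $\bar\partial v_{j+1}=\gamma_{j+1}$ by Lemma 3 and set $\gamma_j=\tau_j-\iota v_{j+1}$. At each step $\bar\partial\gamma_j=0$ and $\iota\gamma_j=\iota\tau_j$. In total $n^2$ derivatives are lost, and the components of $\gamma_1$ prove (i).

For (ii), apply (i) to $\omega=h^{(a+1)m^*}$. Its derivatives of order at most $m^*$ are $O(\Lambda^{m^*}|h|^{am^*})=O(\Lambda^{2m^*}|g|^{m^*})$. ∎

The next lemma is a version of Shilov's idempotent theorem.

**Lemma 5.** *Let $p=(p_1,\dots,p_r)$ be polynomials with no common zero in $\mathbb D^n$, and let $K$ be their common zero set in $\overline{\mathbb D}^n$. Let $q\in\mathcal P$, and let $X$ be a connected component of $K^\circ=K\setminus V(q)$. For every $m$ there are $N\ge1$ and $g\in A^m$ with $g=q^N$ on $X$ and $g=0$ on $K\setminus X$.*

*Proof.* Put $X'=K^\circ\setminus X$. If $X'$ is empty, take $g=q$. Otherwise let $d,d'$ be the distances to $\overline X,\overline{X'}$, and let $\Delta,\Delta'$ be their regularizations. Choose a smooth $\theta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$.

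The function $\chi=\theta(\Delta/\Delta')$ is smooth off $\overline X\cap\overline{X'}$. It equals $1$ near $X$ and $0$ near $X'$. In $\mathbb D^n$ its derivatives satisfy $|D^\beta\chi|\lesssim d^{-|\beta|}$, and they vanish outside a compact semialgebraic set
$$Y=\{z\in\overline{\mathbb D}^n:c^{-1}d'\le d\le cd'\}.$$

Since $X$ and $X'$ are relatively closed in $K^\circ$, the set $Y$ misses $K^\circ$. By (S2), $|q|^a\lesssim|p|\lesssim d$ on $Y$. Thus, for large $N$, the function $\phi=q^N\chi$ extends to an element of $C^m$. Moreover $\bar\partial\phi=q^N\bar\partial\chi$ satisfies the hypothesis of Lemma 4(i) for the tuple $p$, with $m+n$ in place of $m$.

Lemmas 4(i) and 3 give $\bar\partial\phi=\sum p_j\bar\partial u_j$ with $u_j\in C^m$. Take $g=\phi-\sum p_ju_j$. ∎

## 5. Varieties that touch the polydisc

Let $P$ be a prime ideal whose variety $V=V(P)$ misses $\mathbb D^n$. Put $K=V\cap\overline{\mathbb D}^n$. Let $V_F$ be the Zariski closure of $\pi_F(V)$, that is, the zero set of $P\cap\mathbb C[z_F]$.

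**Lemma 6.** *There is $q\in\mathcal P\setminus P$ such that each connected component $X$ of $K^\circ=K\setminus V(q)$ admits a nonempty $S\subset[n]$ with the following properties.*

1. *The set $\pi_S(X)$ is a relatively open subset of $V_S\cap\mathbb T^S$.*
2. *Each point of $\pi_S(X)$ has a neighbourhood in $V_S\cap\mathbb T^S$ that is a patch contained in $E_S(P)$.*

*Proof.* Choose $q\notin P$ so that the following hold for all $z\in V\setminus V(q)$ and all nonempty $F$, including $F=[n]$:

- $z_F$ is a smooth point of $V_F$, and $\pi_F:V\to V_F$ is a submersion at $z$;
- if $z_F\in\mathbb T^F$, then $V_F\cap\mathbb T^F$ is Zariski dense in $V_F$.

The first condition holds off a proper subvariety by generic smoothness. So does the second, because a proper subvariety of $V_F$ pulls back to a proper subvariety of $V$. As $V$ is irreducible, $q$ exists.

**Real structure.** Suppose $z\in K^\circ$ and $z_F\in\mathbb T^F$. If a polynomial $f$ vanishes on $V_F$, the Laurent polynomial $u\mapsto\overline{f(1/\bar u)}$ vanishes on $V_F\cap\mathbb T^F$. By density it vanishes on $V_F\cap(\mathbb C^*)^F$.

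So, in the complex coordinates $z_j=e^{ix_j}$, the manifold $V_F$ is invariant under conjugation near $z_F$. It is therefore locally the complexification of the real-analytic manifold $V_F\cap\mathbb T^F$. For $G\subset F$, the map $\pi_G:V_F\to V_G$ is a submersion near $z_F$. Hence a small connected neighbourhood $M_F$ of $z_F$ in $V_F\cap\mathbb T^F$ is a patch.

**The set $S$.** Say that a nonempty $C$ is *positive at* $z\in K^\circ$ if $z_C\in\mathbb T^C$ and the tangent space of $V_C$ at $z_C$ is a hyperplane $v\cdot x=0$ with $v_j>0$ for all $j\in C$. For $F=\{j:|z_j|=1\}$, these sets are exactly the positive circuits of $M_F$. Let $S(z)$ be their union.

We claim that $S(z)$ is locally constant. Let $z'\in K^\circ$ be close to $z$. If $z'_C\in\mathbb T^C$, then $C\subset F$ and $z'_C\in M_C$. In that case $C$ is positive at $z'$ exactly when it is positive at $z$, since positive circuits are constant along a patch.

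It remains to check that $z'_C\in\mathbb T^C$ whenever $C$ is positive at $z$. Near $z_C$, the variety $V_C$ is defined by a holomorphic function $\rho$ that is real and has positive partial derivatives at real points. Write $z'_C=e^{i(x+iy)}$ with $x$ real and $y\ge0$ small. Then
$$0=\operatorname{Im}\rho(x+iy)=\nabla\rho(x)\cdot y+O(|y|^2),$$
which forces $y=0$. This proves the claim. Let $S$ be the value of $S(z)$ on $X$. Then $\pi_S(X)\subset\mathbb T^S$.

**Moving the other coordinates inward.** Let $z\in X$ and $F=\{j:|z_j|=1\}$. By (S5b), $M_F$ has a tangent vector $t\ge0$ at $z_F$ with support $F\setminus S$. Lift the tangent vector $it$ of $V_F$ to $T_zV$. The lift is tangent to the fibre of the submersion $\pi_S$.

Moving slightly along a curve in that fibre with this velocity, we reach a point $z^*\in V$ with $z^*_S=z_S$ and $|z^*_j|<1$ for all $j\notin S$. Since $V$ misses $\mathbb D^n$, the set $S$ is nonempty. Since $X$ is open in $K$, we may take $z^*\in X$.

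Finally, $\pi_S:V\to V_S$ is open near $z^*$. So every point of $V_S\cap\mathbb T^S$ close to $z_S$ belongs to both $\pi_S(X)$ and $E_S(P)$. ∎

## 6. Proof of Theorem C

### Necessity

A dense ideal has no zero in $\mathbb D^n$, because point evaluations there are bounded.

Let $M\subset E_F(I)$ be any patch. By (S1) and Baire's theorem, there are a nonempty open piece $M'\subset M$ and an analytic map $\gamma$ with
$$\gamma:M'\to\mathbb D^{[n]\setminus F},\qquad(u,\gamma(u))\in V(I)\quad(u\in M'). \tag{14}$$

Suppose $M$ is not thin. Proposition 2 gives a probability measure $\mu$ of finite energy with small compact support in $M'$. Extend $\gamma$ from that support to a smooth map $\mathbb T^F\to\mathbb D^{[n]\setminus F}$. For each $s$, the norms $\|\gamma^l\|_{C^s}$ decay exponentially in $|l|$.

For a polynomial $h=\sum_lh_l(z_F)z_{[n]\setminus F}^l$, (4) and (1) give
$$\Big|\int h(u,\gamma(u))\,d\mu(u)\Big|\lesssim\sum_l\|\gamma^l\|_{C^s}\|h_l\|_w\lesssim\|h\|_w\sum_l(1+|l|)^{\kappa/2}\|\gamma^l\|_{C^s}.$$
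This bounded functional annihilates $I$ but not $1$. So $I$ is not dense.

### Sufficiency

Suppose $I$ satisfies the condition but is not dense. Since $\mathcal P$ is Noetherian, $I$ lies in an ideal $P$ that is maximal among non-dense ideals. Maximality gives $[P]\cap\mathcal P=P$.

If $I_2$ is dense, then $I_1\subset[I_1I_2]$, so a product of dense ideals is dense. It follows that $P$ is prime: if $f_1f_2\in P$ with $f_1,f_2\notin P$, then $P$ would contain the dense ideal $(P+(f_1))(P+(f_2))$.

The ideal $P$ inherits the condition from $I$. Let $p=(p_1,\dots,p_r)$ generate $P$, and take $K$ and $q$ as in Lemma 6. If $K$ were empty, Lemma 4(ii) and (2) would give $1\in[P]$. So $K\ne\emptyset$, and (S2) gives
$$\operatorname{dist}(z,K)^a\lesssim|p(z)|\qquad(z\in\overline{\mathbb D}^n). \tag{15}$$
We will show that a power of $q$ lies in $[P]$. This is a contradiction, since $[P]\cap\mathcal P=P$ is prime and $q\notin P$.

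Put $m=m_0^*$. Write $\equiv$ for congruence modulo $\sum p_jA^m$, which is contained in $[P]$. Fix a component $X$ of $K^\circ$, with its set $S$, and put $\zeta=\prod_{j\in S}z_j$. Lemma 5 gives $g\in A^{m^*}$ equal to a power of $q$ on $X$ and to $0$ on $K\setminus X$.

**Step 1: a family of corona problems.** The Lipschitz function $|g|(1-|\zeta|^2)$ vanishes on $K$. Let $l\ge1$. Where $1-|\zeta|^2\ge1/(2l)$, (15) gives $|g|^a\lesssim l^a|p|$. Elsewhere $|\zeta^l|^2\ge1/2$. Thus
$$|g|^a\lesssim l^a\,|(\zeta^l,p_1,\dots,p_r)|\quad\text{on }\overline{\mathbb D}^n.$$
Put $f=g^{(a+1)m^*}$. Lemma 4(ii) gives an integer $b$ and functions $u_l\in A^m$ with
$$f\equiv\zeta^lu_l,\qquad\|u_l\|_{C^m}\lesssim(1+l)^b\qquad(l\ge0),$$
where $u_0=f$. For $l'\ge l$ we have
$$fu_l\equiv\zeta^{l'}u_{l'}u_l\equiv\zeta^{l'-l}fu_{l'}. \tag{16}$$

**Step 2: a functional calculus.** For $k\in\mathbb Z^S$, put $U_k=fu_l\,\zeta^lz^k\in A^m$ with $l=|k^-|$. By (16), any larger $l$ gives a congruent function. Also $\|U_k\|_{C^m}\lesssim(1+|k|)^{b+m}$. So, with $s=b+m+n+1$, the formula
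$$\Phi(\psi)=\sum_{k\in\mathbb Z^S}\hat\psi(k)U_k$$
defines a bounded map $C^s(\mathbb T^S)\to A^m$. It satisfies
$$\Phi(\psi)=f^2\,(\psi\circ\pi_S)\ \text{ on }X,\qquad\Phi(\zeta^{-l}h)\equiv fu_lh\quad(h\in\mathbb C[z_S]). \tag{17}$$

**Step 3: annihilating functionals have finite energy.** Let $\lambda$ be a bounded functional on $H_w$ that vanishes on $P$. Then $T=\lambda\circ\Phi$ is a distribution of order at most $s$ on $\mathbb T^S$. By (17), $hT=0$ for $h\in P\cap\mathbb C[z_S]$. Hence $\operatorname{supp}T\subset V_S\cap\mathbb T^S$.

By (17) and (2), $|T(\zeta^{-l}h)|\lesssim(1+l)^b\|h\|_w$ for all $h\in\mathbb C[z_S]$. Writing $\mathbf 1$ for the indicator vector of $S$, duality gives
$$\sum_{k\in\mathbb Z^S,\ k\ge-l\mathbf 1}\frac{|T(z^k)|^2}{w(k+l\mathbf 1)}\lesssim(1+l)^{2b}.$$
When $|k^-|=l$, (1) gives $w(k+l\mathbf 1)\lesssim(1+l)^\kappa w(k^+)$. Summing over $l$ shows that $T$ has finite energy, with $B=2b+\kappa+2$.

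All patches in $E_S(P)$ are thin. Lemma 6 and Proposition 1, applied to smooth cutoffs of $T$, now show that $T$ is supported in the compact semialgebraic set
$$Y=(V_S\cap\mathbb T^S)\setminus\pi_S(X).$$

**Step 4: an element of $[P]$ that is large on $X$.** Let $\psi=\Delta^{s+1}|_{\mathbb T^S}$, where $\Delta$ is the regularized distance to $Y$. If $Y$ is empty, let $\psi=1$. By (S4), $\lambda(\Phi(\psi))=0$ for every $\lambda$ as above. Hence $G_X:=\Phi(\psi)$ lies in $[P]\cap A^m$.

If $z\in\overline X$ and $z_S\in Y$, then $z\notin X$, so $q(z)=0$. By (S2), $\psi\circ\pi_S$ dominates a power of $|q|$ on $X$. Since $f$ is a power of $q$ on $X$, (17) gives $|G_X|\gtrsim|q|^N$ on $X$ for some $N$.

**Step 5: conclusion.** Do this for each of the finitely many components. For large $N$ we have $|q|^N\lesssim\sum_X|G_X|$ on $K$. Both sides are Lipschitz, so on $\overline{\mathbb D}^n$,
$$|q|^N\lesssim\sum_X|G_X|+\operatorname{dist}(\cdot,K).$$
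By (15), $|q|^{aN}\lesssim\sum_X|G_X|+|p|$. Since $m=m_0^*$, Lemma 4(ii) puts a power of $q$ in
$$\sum_XG_XA^{m_0}+\sum_jp_jA^{m_0}\subset[P].$$
This is the desired contradiction. ∎

## 7. Proofs of Theorems A and B

*Proof of Theorem A.* Suppose $V(I)\cap\mathbb D^n=\emptyset$, and let $M\subset E_F(I)$ be a patch. Take $M'$ and $\gamma$ as in (14), and a point $x_0\in M'$.

If $\Gamma_{x_0}=\{0\}$, then (S5b) gives an analytic curve $x(s)$ in $M'$ with $x(0)=x_0$ and all coordinates of $x'(0)$ positive. The map $s\mapsto(e^{ix(s)},\gamma(e^{ix(s)}))$ extends holomorphically near $0$, with values in $V(I)$. At $s=i\varepsilon$, for small $\varepsilon>0$, its value lies in $\mathbb D^n$, which is impossible.

So $\Gamma_{x_0}$ contains a ray. As $w(k)\lesssim1+|k|$, (3) shows that $M$ is thin. By Theorem C, $I$ is dense. The converse is part of Theorem C.

For general $I$, let $I_0$ be the intersection of the $Q_j$ whose varieties meet $\mathbb D^n$, and let $I_1$ be the intersection of the others. Then $I_1$ is dense, so $I_0\subset[I_0I_1]\subset[I]$.

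The reverse inclusion is the known half. Let $u\in V(Q_j)\cap\mathbb D^n$ have maximal ideal $\mathfrak m$. Each $Q_j+\mathfrak m^k$ is defined by linear conditions on a finite jet at $u$, so it is closed in $\mathcal P$. As $Q_j$ is primary, Krull's intersection theorem gives $Q_j=\bigcap_k(Q_j+\mathfrak m^k)$. Thus $I_0$ is closed in $\mathcal P$, and $[I]\cap\mathcal P=I_0$. ∎

*Proof of Theorem B.* Suppose $p(u,v)=0$ with $u\in\mathbb T^F$ and $v\in\mathbb D^{[n]\setminus F}$. Hurwitz's theorem, applied to $p(ru,\cdot)$ as $r\uparrow1$, gives $p(u,\cdot)\equiv0$. So a patch $M\subset E_F((p))$ yields a patch $M\times\mathbb T^{[n]\setminus F}\subset V(p)\cap\mathbb T^n$ with the same cone. Hence only $F=[n]$ has to be tested in Theorem C.

The mixed weights are doubling and include those of $\mathfrak D_\alpha$. It remains to show that, for these weights, $M$ is thin exactly when $\alpha(G)\le\delta_M(G)$ for some positive set $G$.

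Let $G$ be a positive set. The space $\mathcal N_x\cap\mathbb R^G$ contains a vector strictly positive on $G$, so it has a basis of $\delta_M(G)$ such vectors. On the cone they generate, $w(\xi)\asymp(1+|\xi|)^{\alpha(G)}$. If $\alpha(G)\le\delta_M(G)$, the sum in (3) diverges and $M$ is thin.

Conversely, suppose $\alpha(G)>\delta_M(G)$ for every positive set. Let $v_1,\dots,v_r$ be independent positive circuit vectors. We must show that the sum in (3) converges. Up to relabelling, it suffices to treat $\eta_1\ge\dots\ge\eta_r$.

Let $G_j$ be the union of the supports of $v_1,\dots,v_j$. Then $j\le\delta_M(G_j)<\alpha(G_j)$. Group the terms by $2^{t_j}\le1+\eta_j<2^{t_j+1}$, with integers $t_1\ge\dots\ge t_r\ge t_{r+1}=0$. A group has at most $\prod_j2^{j(t_j-t_{j+1})}$ terms, and on it
$$w(v(\eta))\asymp\prod_j2^{\alpha(G_j)(t_j-t_{j+1})}.$$
The sum is therefore bounded by a constant times $\prod_j\sum_{d\ge0}2^{(j-\alpha(G_j))d}<\infty$. ∎

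## 8. Examples

**The Dirichlet space.** For $\alpha=(1,\dots,1)$, the inequality in Theorem B says that $\pi_G|_M$ has rank $0$. Conversely, if $z_i$ is constant on $M$, then $\{i\}$ is a positive set. Thus a polynomial without zeros in $\mathbb D^n$ is cyclic in the Dirichlet space of $\mathbb D^n$ if and only if its zeros on $\mathbb T^n$ lie in finitely many hyperplanes $\{z_i=c\}$.

**Capacity zero is not sufficient.** Let $p=2-(z_1+z_2)z_3\cdots z_n$, $n\ge3$, and $\alpha=(t,\dots,t)$. The zero set on $\mathbb T^n$ is a subtorus, with cone generated by $(1,0,1,\dots,1)$ and $(0,1,1,\dots,1)$. By Theorem B, $p$ is cyclic exactly when $t\le2/n$.

Every probability measure on this subtorus has $\hat\mu(j,-j,0,\dots,0)=1$ for all $j$. Its Riesz energy $\sum_{k\in\mathbb Z^n}|\hat\mu(k)|^2\prod_i(1+|k_i|)^{-t}$ is therefore infinite for $t\le1/2$. So for $n\ge5$ and $2/n<t\le1/2$, the zero set has Riesz capacity zero, yet $p$ is not cyclic.

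**A dense ideal with no cyclic element.** Let $b(u)=(2u-1)/(2-u)$ and
$$I=\big(z_1z_2(2-z_1)-2z_1+1,\ z_3-z_1-1\big).$$
On $V(I)$ we have $z_2=b(z_1)/z_1$. If $|z_1|,|z_3|<1$, then $\operatorname{Re}z_1<0$, so
$$1-|b(z_1)|^2=\frac{3(1-|z_1|^2)}{|2-z_1|^2}<1-|z_1|^2,$$
and hence $|z_2|>1$. By Theorem A, $I$ is dense in $H^2(\mathbb D^3)$.

Suppose $h\in I$ had no zeros in $\mathbb D^3$. Hurwitz's theorem would give $h(u,b(u)/u,\cdot)\equiv0$ for $u\in\mathbb T$ near $-1$. By analytic continuation $h(\frac12,0,0)=0$, a contradiction. So Theorem A cannot be deduced from [NGN] by finding a cyclic polynomial in the ideal.

## References

- [APRSS] A. Aleman, K.-M. Perfekt, S. Richter, C. Sundberg, J. Sunkes, *Cyclicity in the Drury–Arveson space and other weighted Besov spaces*, arXiv:2301.04994.
- [B] L. Bergqvist, *A note on cyclic polynomials in polydiscs*, Anal. Math. Phys. 8 (2018).
- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
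- [BKKLSS] C. Bénéteau, G. Knese, Ł. Kosiński, C. Liaw, D. Seco, A. Sola, *Cyclic polynomials in two variables*, Trans. Amer. Math. Soc. 368 (2016).
- [BS] L. Brown, A. Shields, *Cyclic vectors in the Dirichlet space*, Trans. Amer. Math. Soc. 285 (1984).
- [DP] R. Douglas, V. Paulsen, *Hilbert Modules over Function Algebras*, Longman, 1989.
- [DPSY] R. Douglas, V. Paulsen, C.-H. Sah, K. Yan, *Algebraic reduction and rigidity for Hilbert modules*, Amer. J. Math. 117 (1995).
- [EKZ] Y. Egueh, K. Kellay, M. Zarrabi, *Cyclicity in Besov–Dirichlet spaces from the corona theorem*, 2024.
- [G1] R. Gelca, *Rings with topologies induced by spaces of functions*, arXiv:funct-an/9604006.
- [G2] R. Gelca, *Topological Hilbert Nullstellensatz for Bergman spaces*, arXiv:funct-an/9605006.
- [H1] L. Hörmander, *Generators for some rings of analytic functions*, Bull. Amer. Math. Soc. 73 (1967).
- [H2] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.
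- [Ho] A. Hoffman, *On approximate solutions of systems of linear inequalities*, J. Res. Nat. Bur. Standards 49 (1952).
- [KKRS] G. Knese, Ł. Kosiński, T. Ransford, A. Sola, *Cyclic polynomials in anisotropic Dirichlet spaces*, J. Anal. Math. 138 (2019).
- [MS] M. Mironov, J. Sampat, *Jointly cyclic polynomials and maximal domains*, arXiv:2407.15997.
- [NGN] J. Neuwirth, J. Ginsberg, D. Newman, *Approximation by $\{f(kx)\}$*, J. Funct. Anal. 5 (1970).
- [NZ] R. Nailwal, A. Zalar, *Cyclic polynomials in mixed-weighted Dirichlet-type spaces*, arXiv:2611.34661.
- [R] R. T. Rockafellar, *Convex Analysis*, Princeton, 1970.
- [Sa] J. Sampat, *Complete characterization of cyclic polynomials on polyballs*, arXiv:2611.37886.
- [St] E. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.
- [T] P. Torkinejad Ziarati, *Cyclicity of multipliers on the unit ball of $\mathbb C^n$: a corona-based approach*, arXiv, August 2025.
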